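\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ques}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAs}{Theorem A*}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FP}{\textup{FP}}
\newcommand{\CO}{\mathfrak{CO}}
\newcommand{\HF}{\mathbf{H}\mathfrak{F}}
\newcommand{\ccd}{\mathrm{cd}}
\newcommand{\ucd}{\underline{\mathrm{cd}}}
\newcommand{\ugd}{\underline{\mathrm{gd}}}
\newcommand{\uE}{\underline{E}}
\newcommand{\uC}{\underline{C}}
\newcommand{\uZ}{\underline{\Z}}
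\newcommand{\HH}{\mathrm{H}}
\newcommand{\uH}{\underline{\mathrm{H}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\idn}{\mathrm{ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\der}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rational dimension and proper actions]{Rational cohomological dimension and finite-dimensional proper actions of discrete and totally disconnected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compactly presented totally disconnected locally compact group of rational discrete cohomological dimension at most one acts properly on a tree. We prove counterparts of this theorem in all dimensions. A discrete group of type $\FP_n$ over $\Z$ and of rational cohomological dimension at most $n$ has a finite-dimensional classifying space for proper actions; if it is torsion-free, its integral cohomological dimension is finite (cf.~Theorem~A). A totally disconnected locally compact group of rational discrete cohomological dimension at most $n$ has a finite-dimensional classifying space for proper actions as soon as it has one with cocompact $n$-skeleton (cf.~Theorem~B).

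Moreover, a totally disconnected locally compact group of type $\FP_\infty$ over $\Z$ has finite rational discrete cohomological dimension if, and only if, $\Z$ has a proper permutation resolution of finite length (cf.~Theorem~C).
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Two notions of dimension for a totally disconnected locally compact (= t.d.l.c.) group $G$ are compared in this paper. The first is algebraic: the \emph{rational discrete cohomological dimension} $\ccd_\Q(G)$ of \cite{cw} is the projective dimension of $\Q$ among the $\Q[G]$-modules with open stabilizers. For discrete $G$ it is the usual rational cohomological dimension. The second is geometric. Let $\CO(G)$ be the set of compact open subgroups of $G$. A \emph{model for $\uE G$}, the classifying space for proper actions, is a $G$-CW-complex $X$ with stabilizers in $\CO(G)$ such that $X^K$ is contractible for every $K\in\CO(G)$. The least dimension of a model is denoted by $\ugd(G)$.

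One always has $\ccd_\Q(G)\leq\ugd(G)$. In dimension one there is a converse. By the work of J.R.~Stallings, R.G.~Swan and M.J.~Dunwoody \cite{stal,swan,dun}, a discrete group with $\ccd_\Q(G)\leq 1$ acts on a tree with finite stabilizers. I.~Castellano \cite[Theorem~B]{cast} proved the corresponding statement for compactly presented t.d.l.c. groups (see also \cite{cmw}). From dimension two onwards the two invariants differ: M.~Bestvina and G.~Mess found a torsion-free group with a finite classifying space, $\ccd_\Q=2$ and $\ccd_\Z=3$ (cf.~\cite{bm}, \cite[Example~8.5.8]{davis}). What one may still hope for is that finiteness of $\ccd_\Q(G)$ forces finiteness of $\ugd(G)$. This problem is posed in \cite[\S4.3]{cmn}, as an algebraic form of a conjecture of P.H.~Kropholler and G.~Mislin. We solve it for groups of finite type, beginning with the discrete ones.

\begin{thmA}
Let $G$ be a discrete group of type $\FP_n$ over $\Z$ with $\ccd_\Q(G)\leq n$. Then there is a finite-dimensional model for $\uE G$. In particular, if $G$ is torsion-free, then $\ccd_\Z(G)<\infty$.
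\end{thmA}

The theorem applies to every group of type $\FP_\infty$ with $\ccd_\Q(G)<\infty$, and to every finitely presented group with $\ccd_\Q(G)\leq2$. Its hypotheses have been studied before. Kropholler \cite{kroph}, for groups of type $\FP_\infty$, and I.J.~Leary and B.E.A.~Nucinkis \cite{ln}, in general, deduced from them that the finite subgroups of $G$ have bounded order. The conclusion of Theorem~A was obtained by Kropholler and Mislin \cite{km} for the groups of type $\FP_\infty$ in the class $\HF$, which is defined through actions on finite-dimensional contractible complexes. W.~L\"uck \cite{lueck} obtained it from a bound on the lengths of finite subgroups together with a bound on certain projective dimensions over $\Z$. In both results some finite-dimensionality over $\Z$ is part of the input. As far as we know, Theorem~A is new even for finitely presented torsion-free groups and $n=2$.

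We deduce Theorem~A from a cohomological criterion that involves no finiteness condition.

\begin{thmAs}
For a discrete group $G$, the following are equivalent:
\begin{itemize}
\item[(a)] $\ugd(G)<\infty$, and the finite subgroups of $G$ have bounded order;
\item[(b)] there are $n\geq0$ and $N\geq1$ such that $N\cdot\HH^k(G,M)=0$ for all $k>n$ and all $\Z[G]$-modules $M$;
\item[(c)] there is $n\geq0$ such that $\HH^{n+1}(G,M)$ is a torsion group for every $\Z[G]$-module $M$.
\end{itemize}
If $G$ is torsion-free and satisfies \textup{(b)}, then $\ccd_\Z(G)\leq Nn$.
\end{thmAs}

The constructions of \cite{km} and \cite{lueck} depend on a bound for the length of chains of finite subgroups. A non-discrete t.d.l.c. group has infinite descending chains of compact open subgroups, so that no such bound is available. Our argument does not need one, and it yields the second main theorem.

\begin{thmB}
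Let $G$ be a t.d.l.c. group with $\ccd_\Q(G)\leq n$. Suppose that some model for $\uE G$ has finitely many orbits of cells of dimension at most $n$. Then there is a finite-dimensional model for $\uE G$.
\end{thmB}

Under the ordinary finiteness conditions of \cite{ccc}, which do not refer to fixed point sets, we obtain an algebraic substitute for a finite-dimensional contractible complex.

\begin{thmC}
For a t.d.l.c. group $G$ of type $\FP_\infty$ over $\Z$, the following are equivalent:
\begin{itemize}
\item[(i)] $\ccd_\Q(G)<\infty$;
\item[(ii)] there is a $G$-CW-complex $W$, with compact open stabilizers and finitely many orbits of cells, whose augmentation $C(W)\to\Z$ has a section in the derived category of discrete $\Z[G]$-modules;
\item[(iii)] $\Z$ has a resolution of finite length by permutation $\Z[G]$-modules with compact open stabilizers.
\end{itemize}
\end{thmC}

All of these results rest on one idea. A finiteness condition allows one to clear denominators in a rational chain map to the $n$-skeleton. The outcome is an integral chain map which multiplies the augmentation by some $N\geq1$, and which may be thought of as an $N$-valued map whose values are counted with signs. In Section~\ref{s:sym} we turn it, by a non-linear operation, into an augmentation-preserving chain map to the $N$-th symmetric power of the skeleton. Thus the denominator disappears, at the price of multiplying the dimension by $N$. Section~\ref{s:dim} deals with fixed point sets and contains the proofs of Theorems~A, A* and~B. Theorem~C is proved in Section~\ref{s:perm}.

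The dimensions we obtain depend on $N$, so in the case $n=1$ our results do not replace the sharper ones quoted above. We also have to leave open whether Theorems~A and~B have the following common generalization.

\begin{ques}
Let $G$ be a non-discrete t.d.l.c. group of type $\FP_n$ over $\Z$ with $\ccd_\Q(G)\leq n$. Is $\ugd(G)$ finite?
\end{ques}

\section{Preliminaries on proper actions}\label{s:prel}

Throughout, $G$ is a t.d.l.c. group, possibly discrete.

\subsection{Discrete modules}\label{ss:dis}
A $G$-set or a $G$-module is \emph{discrete} if its stabilizers are open. A $G$-set $S$ is \emph{proper} if its stabilizers are compact and open, and then $\Z[S]$ is called a \emph{proper permutation module}. Note that a compact subgroup of $G$ has finite orbits on every discrete $G$-set. Note also that the setwise stabilizer of a non-empty finite subset of a proper $G$-set is compact and open, because it contains the pointwise stabilizer with finite index.

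\begin{fact}[\protect{\cite[Prop.~3.2]{cw}}]\label{fact:proj}
If $S$ is a proper $G$-set, then $\Q[S]$ is a projective object in the category of discrete $\Q[G]$-modules.
\end{fact}

As in \cite{ccc}, $G$ is \emph{of type $\FP_n$ over $\Z$}, $0\leq n\leq\infty$, if $\Z$ has a resolution by proper permutation modules that are finitely generated in degrees $\leq n$. For discrete groups this is equivalent to the classical definition. Compactly presented groups are of type $\FP_2$ over $\Z$.

Augmentations of chain complexes are denoted by $\eps$, and when convenient we regard $\eps$ as the differential $\der_0$. A chain map $f$ between complexes augmented over the same object has \emph{weight} $N\in\Z$ if $\eps\circ f=N\eps$. For a complex $P$ we write $P_{\leq n}$ for the subcomplex formed by its terms of degree $\leq n$, and $P[j]$ for $P$ with all degrees raised by $j$.

\subsection{Bredon modules}\label{ss:bredon}
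A \emph{Bredon module} is a contravariant functor from the category of $G$-sets $G/K$, $K\in\CO(G)$, to abelian groups (cf.~\cite{cmn}). Let $\uZ$ be the constant functor with value $\Z$. A proper $G$-set $S$ defines a Bredon module
\begin{equation}\label{eq:free}
\uZ[S]\colon G/K\longmapsto\Z[S^K],
\end{equation}
on which the $G$-map $G/K'\to G/K$ with $K'\mapsto gK$ acts as multiplication by $g$. It is a direct sum of linearized representable functors, hence projective. We put $\uH^k(G,A)=\Ext^k(\uZ,A)$ and denote the projective dimension of $\uZ$ by $\ucd(G)$. If $G$ is discrete and torsion-free, Bredon modules are just $\Z[G]$-modules and $\ucd(G)=\ccd_\Z(G)$.

Let $X$ be a $G$-CW-complex with stabilizers in $\CO(G)$. The stabilizer of a cell fixes it pointwise, so the cellular chain complex $C(X)$ consists of proper permutation modules, and $\uC(X)\colon G/K\mapsto C(X^K)$ is a complex of modules of the form \eqref{eq:free}. If $X$ is a model for $\uE G$, then $\uC(X)$ is a projective resolution of $\uZ$, and $C(X)$, being the directed union of the $C(X^K)$, is a resolution of $\Z$. We use the equivariant version of the Eilenberg--Ganea theorem.

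\begin{fact}[\protect{\cite[Theorems~0.1 and~0.2]{lm}}]\label{fact:eg}
One has $\ugd(G)\leq\max\{3,\ucd(G)\}$.
\end{fact}

\subsection{Simplicial $G$-sets}\label{ss:simp}
A simplicial set $Y$ has \emph{dimension $\leq n$} if all its simplices of degree $>n$ are degenerate. In this case the cartesian power $Y^k$, and hence every quotient of $Y^k$, has dimension $\leq kn$. We write $\Z[Y]$ for the free simplicial abelian group on $Y$. Taking the sum of the coefficients, in every degree, is a homomorphism $\eps$ from $\Z[Y]$ to the constant simplicial group $\Z$. The normalized complex $C(Y)$ of $\Z[Y]$ is the cellular chain complex of the realization of $Y$. A simplicial $G$-set $Y$ is \emph{proper} if every $Y_m$ is. Its realization is then a $G$-CW-complex as in \S\ref{ss:bredon}, and $\uC(Y)$ is the functor $G/K\mapsto C(Y^K)$.

\begin{fact}[\protect{Dold--Kan, cf.~\cite[\S8.4]{weibel}}]\label{fact:dk}
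Normalization is an equivalence from simplicial abelian groups to non-negative chain complexes, under which homotopy groups correspond to homology groups. It has an inverse $\Gamma$ such that each $(\Gamma P)_m$ is, naturally in $P$, a finite direct sum of terms of $P$.
\end{fact}

\begin{ex}\label{ex:E}
For a non-empty set $S$, the simplicial set $E(S)$ with $E(S)_m=S^{m+1}$ is contractible. If $S$ is a proper $G$-set, then $E(S)$ is proper and $E(S)^K=E(S^K)$. Hence for $S=\bigsqcup_{K\in\CO(G)}G/K$ the realization of $E(S)$ is a model for $\uE G$.
\end{ex}

\section{Symmetric powers}\label{s:sym}

\subsection{The maps $\lambda^k$}\label{ss:lambda}
For a set $S$ and $k\geq1$ let $\SP^k(S)=S^k/\Sigma_k$, where $\Sigma_k$ is the symmetric group. We identify $\Z[\SP^k(S)]$ with the group of homogeneous integral polynomials of degree $k$ in the commuting variables $s\in S$. For $a=\sum_s a_s\,s\in\Z[S]$ define $\lambda^k(a)\in\Z[\SP^k(S)]$ by the identity of formal power series
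\begin{equation}\label{eq:lambda}
\prod_{s\in S}(1+st)^{a_s}=1+\sum_{k\geq1}\lambda^k(a)\,t^k .
\end{equation}
Negative exponents are allowed, since $1+st$ is invertible over the integers. E.g.,
$$\lambda^2(x+y+z-w)=xy+xz+yz-xw-yw-zw+w^2 .$$
The maps $\lambda^k$ are not additive, but they have the two properties we need.

\begin{lem}\label{lem:lambda}
The map of sets $\lambda^k\colon\Z[S]\to\Z[\SP^k(S)]$ is natural with respect to arbitrary maps $u\colon S\to S'$, and $\eps(\lambda^k(a))=\binom{\eps(a)}{k}$ for all $a\in\Z[S]$.
\end{lem}
\begin{proof}
The substitution $s\mapsto u(s)$ is a ring homomorphism, and it transforms the left-hand side of \eqref{eq:lambda} for $a$ into the left-hand side for $\sum_s a_s\,u(s)$. This proves naturality. The substitution $s\mapsto1$ transforms it into $(1+t)^{\eps(a)}$, which gives the formula.
\end{proof}

For a simplicial set $Y$ we define $\SP^k(Y)$ degreewise.

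\begin{prop}\label{prop:weight}
Let $N\geq1$.
\begin{itemize}
\item[(a)] If $Y$ is a proper simplicial $G$-set of dimension $\leq n$, then $\SP^N(Y)$ is a proper simplicial $G$-set of dimension $\leq Nn$.
\item[(b)] Let $X$ and $Y$ be simplicial sets, and let $f\colon X\to\Z[Y]$ be a map of simplicial sets with $\eps(f(x))=N$ for all simplices $x$. Then $\lambda^N\circ f$ induces a chain map $C(X)\to C(\SP^N(Y))$ of weight $1$, which is natural in the triple $(X,Y,f)$.
\end{itemize}
\end{prop}
\begin{proof}
(a) The stabilizer of a monomial $y_1\cdots y_N$ lies between the pointwise and the setwise stabilizer of $\{y_1,\dots,y_N\}$, so it is compact and open. The bound on the dimension holds because $\SP^N(Y)$ is a quotient of $Y^N$.

(b) By Lemma~\ref{lem:lambda}, $\lambda^N$ commutes with faces and degeneracies. So $\lambda^N\circ f\colon X\to\Z[\SP^N(Y)]$ is a map of simplicial sets, all of whose values have augmentation $\binom NN=1$. Its linear extension $\Z[X]\to\Z[\SP^N(Y)]$ is a homomorphism of simplicial abelian groups commuting with $\eps$, and we normalize it. Naturality follows from Lemma~\ref{lem:lambda} as well.
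\end{proof}

\subsection{Cohomology of finite exponent}\label{ss:exp}
We first record a standard truncation argument.

\begin{lem}\label{lem:trunc}
Let $P$ be a projective resolution of an object $Z$ of an abelian category. Let $n\geq0$ and $B=\ker(\der_n)$, and let $\beta\in\Ext^{n+1}(Z,B)$ be the class of the cocycle $\der_{n+1}\colon P_{n+1}\to B$. If $N\beta=0$, then there is a chain map $f\colon P\to P_{\leq n}$ of weight $N$, and $f_n$ vanishes on $B$.
\end{lem}
\begin{proof}
By hypothesis there is $r\colon P_n\to B$ with $r\circ\der_{n+1}=N\der_{n+1}$. Put $f_k=N\cdot\id$ for $k<n$, $f_n=N\cdot\id-r$, and $f_k=0$ for $k>n$. Then $f_n\circ\der_{n+1}=0$ and $\der_n\circ f_n=N\der_n$, as required.
\end{proof}

\begin{prop}\label{prop:exp}
Let $n\geq0$ and $N\geq1$. If $N\cdot\uH^{n+1}(G,A)=0$ for every Bredon module $A$, then $\ucd(G)\leq Nn$.
\end{prop}
\begin{proof}
Let $E$ be the simplicial model for $\uE G$ of Example~\ref{ex:E}, let $Y$ be its $n$-skeleton, and let $W=\SP^N(Y)$. Lemma~\ref{lem:trunc} provides a chain map $\uC(E)\to\uC(E)_{\leq n}=\uC(Y)$ of weight $N$. By Fact~\ref{fact:dk}, its value at $G/K$ is the normalization of a unique homomorphism
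$$f_K\colon\Z[E^K]\longrightarrow\Z[Y^K].$$
As normalization is faithful, $f_K$ is natural in $G/K$ and $\eps\circ f_K=N\eps$. Apply Proposition~\ref{prop:weight}(b) to the restriction of $f_K$ to $E^K$, and compose with the inclusion $\SP^N(Y^K)\subseteq W^K$. The resulting chain maps $C(E^K)\to C(W^K)$ are natural in $G/K$, i.e., they form a chain map
$$\varphi\colon\uC(E)\longrightarrow\uC(W)$$
of weight $1$.

Since $\uC(W)$ consists of projectives and $\uC(E)$ is a resolution, there is also a chain map $\psi\colon\uC(W)\to\uC(E)$ of weight $1$. By the comparison theorem, $\psi\circ\varphi$ is homotopic to the identity. By Proposition~\ref{prop:weight}(a), it vanishes in degrees $>Nn$. Hence $\uH^k(G,A)=0$ for all $k>Nn$ and all $A$.
\end{proof}

\begin{rem}\label{rem:credit}
Formula \eqref{eq:lambda} is the usual definition of the $\lambda$-operations on a monoid ring, and the identity $\binom NN=1$ is the classical reason why a non-zero $\lambda$-ring has characteristic zero. The application of symmetric powers to simplicial modules goes back to A.~Dold \cite{dold}.

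Proposition~\ref{prop:exp} also extends a theorem of J-P.~Serre. If a torsion-free discrete group $G$ has a subgroup of index $N$ and cohomological dimension $n$, the hypothesis holds by transfer. Then $Nn$ is the dimension of the complex that Serre builds from $N$ copies of a complex for the subgroup (cf.~\cite[\S VIII.3]{brown}). In the argument above no subgroup of finite index is needed.
\end{rem}

\section{The dimension theorems}\label{s:dim}

The hypothesis of Proposition~\ref{prop:exp} concerns Bredon cohomology, whereas our theorems assume something about $G$-modules only. The difficulty is that an equivariant chain map sends a cell fixed by $K$ to a $K$-invariant chain, which need not be a combination of cells fixed by $K$. We show that this discrepancy is harmless, provided that the orbits which occur have bounded size.

Let us call a Bredon module $M$ \emph{tame} if there are $k\geq0$ and $N\geq1$ such that $N\cdot\Ext^j(M,A)=0$ for all $j>k$ and all Bredon modules $A$. The following properties are immediate from the definition and the long exact $\Ext$-sequence:
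\begin{itemize}
\item[(T1)] projective modules are tame;
\item[(T2)] if two terms of a short exact sequence are tame, so is the third;
\item[(T3)] if a positive multiple of $\id_M$ factors through a tame module, then $M$ is tame.
\end{itemize}

For a proper $G$-set $S$ and an integer $r\geq0$, let $M_r(S)$ be the Bredon module whose value at $G/K$ is the group of all $K$-invariant elements of $\Z[S]$ that are supported on $K$-orbits of size $\leq r$. Morphisms act as in \eqref{eq:free}.

\begin{lem}\label{lem:short}
The Bredon module $M_r(S)$ is tame.
\end{lem}
\begin{proof}
Since $M_0(S)=0$, by (T2) it suffices to prove that $M_r(S)/M_{r-1}(S)$ is tame for every $r\geq1$. The value of this quotient at $G/K$ has as a basis the $K$-orbits $O\subseteq S$ of size exactly $r$. The morphism $G/K'\to G/K$ given by $g$ sends $O$ to $gO$ if this is a single $K'$-orbit, and to $0$ otherwise.

For $1\leq k\leq r$ let $T_k$ be the proper $G$-set of ordered $k$-tuples $\alpha=(A_1,\dots,A_k)$ of pairwise disjoint non-empty subsets of $S$ whose union has $r$ elements. For $\alpha\in T_k^K$ let $c_K(\alpha)$ be the number of $K$-orbits on this union, so that $k\leq c_K(\alpha)\leq r$. This number cannot decrease when $K$ is replaced by a subgroup. Hence the tuples with $c_K(\alpha)\geq j$ span a Bredon submodule $F_k^j$, and
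\begin{equation}\label{eq:filt}
\uZ[T_k]=F_k^k\supseteq F_k^{k+1}\supseteq\dots\supseteq F_k^{r+1}=0 .
\end{equation}
Put $Q_k^j=F_k^j/F_k^{j+1}$. A basis of $Q_j^j(G/K)$ is given by the ordered $j$-tuples of distinct $K$-orbits of total size $r$. In particular $Q_1^1\cong M_r(S)/M_{r-1}(S)$.

Let $k<j\leq r$. A surjection $\phi\colon\{1,\dots,j\}\to\{1,\dots,k\}$ defines a $G$-map $T_j\to T_k$, which merges the subsets whose indices have the same image. It does not change the union, so it induces a morphism $Q_j^j\to Q_k^j$. Summing over all surjections one obtains
$$\mu\colon\bigoplus_\phi Q_j^j\longrightarrow Q_k^j .$$
A basis element $\alpha$ of $Q_k^j(G/K)$ is the image of exactly $j!$ basis elements of the source, one for each ordering of the $j$ orbits in its union. Let $\tau(\alpha)$ be their sum. Then $\tau$ is a morphism of Bredon modules. Indeed, consider the morphism $G/K'\to G/K$ given by $g$. If the $g$-translates of the $j$ orbits are $K'$-orbits, it maps the $j!$ preimages of $\alpha$ bijectively to those of $g\alpha$. If they are not, it maps both $\alpha$ and all its preimages to $0$. As $\mu\circ\tau=j!\cdot\id$, (T2) and (T3) show that $Q_k^j$ is tame whenever $Q_j^j$ is.

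We conclude by descending induction on $k$. Suppose that $Q_j^j$ is tame for $k<j\leq r$. Then $F_k^{k+1}$ is tame, by \eqref{eq:filt} and (T2). Since $F_k^k$ is projective, $Q_k^k$ is tame too. The case $k=1$ is the claim.
\end{proof}

\begin{prop}\label{prop:crit}
Let $X$ be a model for $\uE G$, and let $f\colon C(X)\to C(X)$ be a $G$-equivariant chain map. Suppose that there are integers $N,r\geq1$ and $n\geq0$ such that
\begin{itemize}
\item[(i)] $f$ has weight $N$;
\item[(ii)] $f$ vanishes in degrees $>n$;
\item[(iii)] for every cell $\sigma$, the chain $f(\sigma)$ is supported on $G_\sigma$-orbits of size $\leq r$.
\end{itemize}
Then $\ugd(G)<\infty$.
\end{prop}
\begin{proof}
Let $S_k$ be the set of $k$-cells of $X$. Put $D_k=M_r(S_k)$ for $0\leq k\leq n$, and $D_k=0$ otherwise. If a cell $\rho$ occurs in the boundary of a cell $\sigma$, then $G_\sigma\subseteq G_\rho$, so that $|K\rho|\leq|K\sigma|$ for all $K\in\CO(G)$. Therefore the differential and the augmentation of $C(X)$ make $D$ a complex of Bredon modules augmented over $\uZ$. If $K$ fixes $\sigma$, then $f(\sigma)$ is $K$-invariant and, by (iii), supported on $K$-orbits of size $\leq r$. Thus $f$ restricts to a chain map $\uC(X)\to D$ of weight $N$.

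Since $\uC(X)\to\uZ$ is a quasi-isomorphism, multiplication by $N$ on $\uH^j(G,A)$ factors through the hyper-$\Ext$ group $\Ext^j(D,A)$. The latter has a filtration whose $n+1$ factors are subquotients of the groups $\Ext^{j-k}(D_k,A)$, $0\leq k\leq n$. By Lemma~\ref{lem:short}, for large $j$ these groups are annihilated by a positive integer that does not depend on $A$. The same is then true of $\uH^j(G,A)$, and the claim follows from Proposition~\ref{prop:exp} and Fact~\ref{fact:eg}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $X$ be a model with finitely many orbits of cells of dimension $\leq n$. By Fact~\ref{fact:proj}, $C(X)\otimes\Q$ is a projective resolution of $\Q$ by discrete $\Q[G]$-modules. Mapping it to a projective resolution of length $\leq n$ and back, one obtains an equivariant chain endomorphism $f'$ of $C(X)\otimes\Q$ of weight $1$ that vanishes in degrees $>n$. Let $\sigma_1,\dots,\sigma_m$ represent the orbits of cells of dimension $\leq n$. Let $N$ be a common denominator for the coefficients of the chains $f'(\sigma_i)$, and let $r\geq1$ bound the sizes of their supports. As the support of $f'(\sigma)$ is $G_\sigma$-invariant, Proposition~\ref{prop:crit} applies to $f=Nf'$.
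\end{proof}

We now prove Theorem~A* through the implications $(a)\Rightarrow(b)\Rightarrow(c)\Rightarrow(a)$, the second of which is trivial. The bound for torsion-free groups is a special case of Proposition~\ref{prop:exp}.

\begin{proof}[Proof of $(a)\Rightarrow(b)$]
Let $X$ be a model of finite dimension $n$, and let $L\geq1$ be a common multiple of the orders of the finite subgroups. Consider the spectral sequence
$$E_1^{p,q}=\prod_\sigma\HH^q(G_\sigma,M)\ \Longrightarrow\ \HH^{p+q}(G,M),$$
where $\sigma$ runs over representatives of the orbits of $p$-cells (cf.~\cite[\S VII.7]{brown}). It is concentrated in the columns $0\leq p\leq n$, and $L$ annihilates its terms with $q>0$. So (b) holds with $N=L^{n+1}$.
\end{proof}

\begin{proof}[Proof of $(c)\Rightarrow(a)$]
Let $F$ be a free resolution of $\Z$ over $\Z[G]$, and define $B$ and $\beta\in\HH^{n+1}(G,B)$ as in Lemma~\ref{lem:trunc}. By (c), $\beta$ has finite order $N$. Hence there is a chain map $f\colon F\to F_{\leq n}$ of weight $N$ with $f_n(B)=0$.

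For a finite subgroup $K$, dimension shifting in Tate cohomology gives an isomorphism $\Z/|K|\Z=\widehat{\HH}{}^0(K,\Z)\to\HH^{n+1}(K,B)$, which sends $1$ to the restriction of $\pm\beta$. Thus $|K|$ divides $N$.

Let $X$ be any model for $\uE G$. Starting from $h_{-1}=\id_\Z$, we construct homomorphisms of $\Z[G]$-modules $h_k\colon C_k(X)\to F_k$ satisfying
\begin{equation}\label{eq:h}
\der\circ h_k=N\,h_{k-1}\circ\der,\qquad 0\leq k\leq n .
\end{equation}
Suppose that $h_{k-1}$ is given, and let $\sigma$ represent an orbit of $k$-cells. The element $h_{k-1}(\der\sigma)$ is a $G_\sigma$-invariant cycle of the augmented complex $F$, so it equals $\der a$ for some $a\in F_k$. We put
$$h_k(\sigma)=\frac{N}{|G_\sigma|}\sum_{g\in G_\sigma}ga$$
and extend equivariantly. Then \eqref{eq:h} holds.

The maps $h'_k=N^{n-k}h_k$, $-1\leq k\leq n$, commute with the differentials. In particular $h'_n$ sends boundaries into $B$, where $f_n$ vanishes. So the maps $f_k\circ h'_k$, extended by zero in degrees $>n$, form a chain map $C(X)\to F$ of weight $N^{n+2}$. Compose it with a chain map $F\to C(X)$ of weight $1$, which exists because $F$ is free. The result satisfies conditions (i) and (ii) of Proposition~\ref{prop:crit}. It satisfies (iii) with $r=N$, because $|G_\sigma|\leq N$ for all $\sigma$. Hence $\ugd(G)<\infty$.
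\end{proof}

\begin{proof}[Proof of Theorem~A]
We clear denominators, as in \cite{kroph,ln}. Let $F$ be a free resolution of $\Z$ that is finitely generated in degrees $\leq n$, and let $Z$ be the image of $\der_n$. Then $Z$ is finitely generated, and $Z\otimes\Q$ is a projective $\Q[G]$-module because $\ccd_\Q(G)\leq n$. Choose a section $s$ of $F_n\otimes\Q\to Z\otimes\Q$, and $N\geq1$ with $Ns(Z)\subseteq F_n$. Then $N\cdot\id_Z$ factors through $F_n$, so $N$ annihilates $\Ext^1_{\Z[G]}(Z,M)\cong\HH^{n+1}(G,M)$ for every $M$. Now apply Theorem~A*.
\end{proof}

\begin{cor}\label{cor:hf}
For a discrete group $G$ of type $\FP_\infty$ over $\Z$, the conditions $\ccd_\Q(G)<\infty$, $\ugd(G)<\infty$ and $G\in\HF$ are equivalent. If they hold and $G$ is torsion-free, then $G$ is of type $\FP$ over $\Z$.
\end{cor}
\begin{proof}
The first condition implies the second by Theorem~A, the second implies the third by the definition of $\HF$, and the third implies the first by \cite{kroph} (see also \cite{km}). A group of type $\FP_\infty$ and of finite cohomological dimension is of type $\FP$ (cf.~\cite[Prop.~VIII.6.1]{brown}).
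\end{proof}

\section{Permutation resolutions for t.d.l.c. groups of finite rational discrete cohomological dimension}\label{s:perm}

Let $\DD$ be the derived category of the abelian category of discrete $\Z[G]$-modules. It contains the bounded derived category as a full subcategory. We write $\HH^k(G,M)=\Hom_\DD(\Z,M[k])$. For $K\in\CO(G)$, induction and restriction are exact and adjoint to each other, so that
\begin{equation}\label{eq:shapiro}
\Hom_\DD(\Z[G/K],M[k])\cong\HH^k(K,M),
\end{equation}
where the right-hand side is the cohomology of the profinite group $K$.

\begin{prop}\label{prop:section}
Let $G$ be a t.d.l.c. group of type $\FP_n$ over $\Z$ with $\ccd_\Q(G)\leq n$. Then there is a finite-dimensional proper simplicial $G$-set $W$ such that $\eps\colon C(W)\to\Z$ has a section in $\DD$.
\end{prop}
\begin{proof}
Choose an exact sequence
$$0\longrightarrow P_{n+1}\longrightarrow P_n\longrightarrow\cdots\longrightarrow P_0\longrightarrow\Z\longrightarrow0$$
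in which $P_0,\dots,P_n$ are finitely generated proper permutation modules, and let $P$ be the complex of the $P_k$. Let $Q$ be the complex with $Q_k=P_k\otimes\Q$ for $k<n$, $Q_n=(P_n/P_{n+1})\otimes\Q$, and $Q_k=0$ for $k>n$. By Fact~\ref{fact:proj} and the hypothesis $\ccd_\Q(G)\leq n$, it is a projective resolution of $\Q$.

Fix $U\in\CO(G)$ and let $Y$ be the $n$-skeleton of $E(G/U)$. There is an equivariant chain map $Q\to C(E(G/U))\otimes\Q$ of weight $1$, and its image lies in $C(Y)\otimes\Q$. The composite $P\to Q\to C(Y)\otimes\Q$ vanishes in degree $n+1$, and in the other degrees $P$ is finitely generated. So a multiple of it is a chain map $f\colon P\to C(Y)$ of some weight $N\geq1$.

By Fact~\ref{fact:dk}, $\Gamma P$ is a simplicial discrete $\Z[G]$-module with an augmentation $\eps\colon\Gamma P\to\Z$. Let $X=\eps^{-1}(1)$, which is a simplicial $G$-set with open stabilizers. As a simplicial set, $X$ is a translate of $\ker(\eps)$, whose homotopy groups vanish because $P$ is a resolution. Thus $X$ is contractible, and $C(X)\to\Z$ is an isomorphism in $\DD$.

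The map $\Gamma f$ restricts to an equivariant map $X\to\Z[Y]$ whose values have augmentation $N$. Put $W=\SP^N(Y)$. By Proposition~\ref{prop:weight}, $W$ is proper and finite-dimensional, and there is an equivariant chain map $C(X)\to C(W)$ of weight $1$. This map represents the required section.
\end{proof}

\begin{cor}\label{cor:sub}
Let $G$ be as in Proposition~\ref{prop:section}, e.g., a compactly presented t.d.l.c. group with $\ccd_\Q(G)\leq2$. Then the integral cohomological dimensions of the torsion-free discrete subgroups of $G$ have a common finite bound. Moreover, $\ugd(H)<\infty$ for every discrete subgroup $H$ whose finite subgroups have bounded order.
\end{cor}
\begin{proof}
Let $d=\dim W$, and let $L$ be the least common multiple of the orders of the finite subgroups of $H$. Restricting the section to $H$ shows that $\HH^k(H,M)$ is a direct summand of $\Ext^k_{\Z[H]}(C(W),M)$. This group has a filtration whose factors are subquotients of products of groups $\HH^{k-p}(H_\sigma,M)$, $0\leq p\leq d$, where the cell stabilizers $H_\sigma$ are finite. Hence $L^{d+1}$ annihilates $\HH^k(H,M)$ for $k>d$. If $L=1$ this means that $\ccd_\Z(H)\leq d$, and in general Theorem~A* applies.
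\end{proof}

Permutation modules are not projective over $\Z$, so two lemmas are needed to pass from a section in $\DD$ to an actual resolution. The device of using finite permutation resolutions that are free in low degrees is taken from the work of P.~Balmer and M.~Gallauer on finite groups \cite{bg}.

\begin{lem}\label{lem:mfree}
Let $\Phi$ be a finite group and let $m\geq0$. Then $\Z$ has a resolution $R$ of finite length by finitely generated permutation $\Z[\Phi]$-modules such that $R_i$ is free for $i\leq m$.
\end{lem}
\begin{proof}
Let $\Omega$ be the disjoint union of $2m+2$ copies of the $\Phi$-set $\Phi$. Let $V$ be the barycentric subdivision of the boundary of the cross-polytope in $\R^\Omega$, a sphere of dimension $t=|\Omega|-1$. The stabilizer of a simplex of $V$ fixes it pointwise. The group $\Phi$ preserves the orientation of $V$, because the number of copies is even. The fixed point set of a non-trivial element has codimension at least $2m+2$. So the reduced cochain complex, graded by $R_i=\widetilde C^{\,t-i}(V)$, has the required properties.
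\end{proof}

We call a complex \emph{finite} if it is bounded, concentrated in non-negative degrees, and consists of finitely generated proper permutation $\Z[G]$-modules.

\begin{lem}\label{lem:lift}
Let $D$ be a finite complex, $B$ a bounded complex of discrete $\Z[G]$-modules, and $\pi\colon B\to D$ a surjective quasi-isomorphism. Then there are a finite complex $D'$ and a quasi-isomorphism $D'\to B$.
\end{lem}
\begin{proof}
We use induction on the number of orbits in a permutation basis of $D$; for $D=0$ one takes $D'=0$.

\noindent\textbf{Case 1.} Let $D=\Z[G/K][j]$. As $\ker(\pi)$ is acyclic, the preimage $B^0$ of the subgroup generated by the trivial coset is a complex of $\Z[K]$-modules, and $\pi\colon B^0\to\Z[j]$ is a quasi-isomorphism. Let $A_0\subseteq B^0_j$ be the $\Z[K]$-submodule generated by a cycle mapping to $1$. Given $A_i$, let $A_{i+1}\subseteq B^0_{j+i+1}$ be a finitely generated $\Z[K]$-submodule that $\der$ maps onto the kernel of $A_i\to A_{i-1}$, where $A_{-1}=\Z$. Such a submodule exists: the kernel consists of boundaries, and $A_i$ is a finitely generated abelian group since $K$-orbits are finite.

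Since $B$ is bounded, $A$ is a resolution of $\Z$ of some finite length $m$, and $K$ acts on it through the quotient $\Phi$ by an open normal subgroup. Let $R$ be as in Lemma~\ref{lem:mfree}. By freeness, the identity of $\Z$ lifts to compatible maps $R_i\to A_i$ for $i\leq m$. Extended by zero they form a chain map, because $A_m\to A_{m-1}$ is injective. By adjunction one obtains a chain map $\idn_K^G(R)[j]\to B$ whose composite with $\pi$ is a quasi-isomorphism. So $D'=\idn_K^G(R)[j]$ will do.

\noindent\textbf{Case 2.} In general, omitting one orbit in the top degree yields a subcomplex $D_1$ with $D/D_1\cong\Z[G/K][j]$. By induction there are a finite complex $D_1'$ and a quasi-isomorphism $D_1'\to\pi^{-1}(D_1)$. Let $u\colon D_1'\to B$ be the resulting map. The natural map $\cone(u)\to D/D_1$ is a surjective quasi-isomorphism, so Case~1 provides a finite complex $D_2'$ and a quasi-isomorphism $D_2'\to\cone(u)$.

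In the homotopy category of complexes, the composite $D_2'\to\cone(u)\to D_1'[1]$ is part of a distinguished triangle
$$D_1'\longrightarrow D'\longrightarrow D_2'\longrightarrow D_1'[1],$$
where $D'=D_1'\oplus D_2'$ as a graded module. The identity of $D_1'$ and the map $D_2'\to\cone(u)$ extend to a morphism from this triangle to the triangle of $u$. Its component $D'\to B$ is a quasi-isomorphism by the five lemma.
\end{proof}

\begin{proof}[Proof of Theorem~C]
$(i)\Rightarrow(ii)$. Let $W$ be as in Proposition~\ref{prop:section}, of dimension $d$. The cohomology of a profinite group commutes with direct limits of discrete modules (cf.~\cite[\S I.2.2]{serre}). By \eqref{eq:shapiro} and the spectral sequence of a resolution of $\Z$ by finitely generated proper permutation modules, the same holds for the functors $\HH^k(G,-)$. By the five lemma and induction on $d$, the functors $\Hom_\DD(\Z,-[k])$ then commute with direct limits of complexes concentrated in degrees $0,\dots,d$. The realization of $W$ is the directed union of its $G$-subcomplexes with finitely many orbits of cells. So the section factors through the chain complex of one of them.

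$(ii)\Rightarrow(iii)$. Let $D=C(W)$, and let $s\colon\Z\to D$ be a section of $\eps$ in $\DD$. Write the idempotent $s\circ\eps$ as a fraction $e\circ\pi^{-1}$, where $\pi,e\colon B\to D$ are chain maps, $B$ is bounded and $\pi$ is a quasi-isomorphism. After adding the contractible complex $\cone(\id_D)[-1]$ to $B$ we may assume that $\pi$ is surjective. Composing with the map of Lemma~\ref{lem:lift}, we obtain a fraction $e'\circ(\pi')^{-1}$ for $s\circ\eps$ in which the source $D'$ of $\pi'$ and $e'$ is finite.

Let $T$ be the cone of the chain map
$$\theta\colon\bigoplus_{i\geq0}D'\longrightarrow\bigoplus_{i\geq0}D$$
that sends the $i$-th summand to the $i$-th summand by $\pi'$ and to the $(i+1)$-st by $-e'$. Then $T$ is a bounded complex of proper permutation modules, concentrated in non-negative degrees. On homology $\theta$ is injective, and its cokernel is the direct limit of copies of $\HH_\bullet(D)$ along $s_*\circ\eps_*$. Since $\eps_*\circ s_*=\id$, this limit is the trivial module $\Z$ in degree $0$. So $T$ is a resolution of $\Z$.

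$(iii)\Rightarrow(i)$. Tensor the resolution with $\Q$ and apply Fact~\ref{fact:proj}.
\end{proof}

\end{document}
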